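\documentclass[12pt]{article}
\usepackage[margin=1in, a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\def\RR{{\mathbb R}}
\def\Sph{{\mathbb S}}
\def\eps{{\varepsilon}}
\def\mcA{{\mathcal A}}
\def\mcD{{\mathcal D}}
\def\mcE{{\mathcal E}}
\def\mcG{{\mathcal G}}
\def\mcH{{\mathcal H}}
\def\mcX{{\mathcal X}}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem\rm}[section]
\newtheorem{corollary}[theorem]{\sc Corollary\rm}
\newtheorem{lemma}[theorem]{\sc Lemma\rm}
\newtheorem{proposition}[theorem]{\sc Proposition\rm}

\begin{document}
\title{Global minimality of the $\Sph^n$-valued and $\RR^{n+1}$-valued vortex solutions in the $n$-dimensional unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the easy-plane energy of $\Sph^n$-valued maps on the unit ball $B\subset\RR^n$, and its $\RR^{n+1}$-valued Ginzburg-Landau relaxation, under the boundary condition $m(x)=(x,0)$. In the open dimensions $2\le n\le 6$, and for all values of the parameters, we prove that the global minimizers are exactly the rotationally symmetric vortex solutions. This answers two questions of Ignat and Nguyen. The main step is a Dirac operator argument showing that $x/|x|$ minimizes every nondecreasing convex function of the norm of the gradient, even when a set may be cut out at the price of its perimeter.
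\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A vortex in an easy-plane ferromagnet avoids a singularity by escaping into an additional direction of the target. It is an open problem whether the rotationally symmetric escaping vortex has the least energy among all maps with the same boundary values. Ignat and Nguyen \cite[Section 1]{IN24} state this problem in the unit ball in dimensions $2\le n\le 6$, both for sphere-valued maps and for a two-parameter Ginzburg-Landau model. We give a positive answer for both models, by one argument that covers all dimensions.

Let $B$ be the unit ball of $\RR^n$, $n\ge2$. We assume that
\begin{equation}\label{Eq:W}
W\in C^2((-\infty,1]) \text{ and } \tilde W\in C^2([0,\infty)) \text{ are convex, nonnegative and vanish at } 0.
\end{equation}
The standard choices are $W(t)=t^2/2$ and $\tilde W(t)=t$. For $\eps,\eta>0$, let
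\begin{align*}
\mcE_\eta(m)&=\int_B\Big[\frac12|\nabla m|^2+\frac1{2\eta^2}\tilde W(m_{n+1}^2)\Big]\,dx, && m\in\mcA_{\Sph},\\
\mcE_{\eps,\eta}(m)&=\int_B\Big[\frac12|\nabla m|^2+\frac1{2\eps^2}W(1-|m|^2)+\frac1{2\eta^2}\tilde W(m_{n+1}^2)\Big]\,dx, && m\in\mcA,
\end{align*}
where
\[
\mcA=\big\{m\in H^1(B,\RR^{n+1}): m(x)=(x,0)\text{ on }\partial B\big\},\qquad \mcA_{\Sph}=\big\{m\in\mcA:|m|=1\big\}.
\]
A map is called symmetric if it has the form $\big(f(r)\frac xr,g(r)\big)$ with $r=|x|$. The following facts about symmetric maps are proved in \cite[Theorems 2.1, 2.4 and 2.6]{IN24}.
\begin{enumerate}[(R1)]
\item For $2\le n\le6$, the minimizers of $\mcE_\eta$ among symmetric maps in $\mcA_\Sph$ are exactly two maps $m_\eta^\pm=(f_\eta\frac xr,\pm g_\eta)$. One has $f_\eta/r,\,g_\eta\in C^2([0,1])$, and $f_\eta'>0$, $g_\eta>0$, $g_\eta'<0$ in $(0,1)$.
\item For $n\ge2$, the minimizers of $\mcE_{\eps,\eta}$ among symmetric maps in $\mcA$ are exactly $m^\pm_{\eps,\eta}=(f_{\eps,\eta}\frac xr,\pm g_{\eps,\eta})$, for one pair of $C^2$ profiles with $f_{\eps,\eta}'>0$ in $(0,1)$. Either $g_{\eps,\eta}\equiv0$ (the non-escaping case), or $g_{\eps,\eta}>0$ and $g_{\eps,\eta}'<0$ in $(0,1)$ (the escaping case).
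\end{enumerate}
The escaping case in (R2) occurs precisely when $2\le n\le 6$, $W'(1)>0$, $\eps<\eps_0$ and $\eta>\eta_0(\eps)$, for thresholds described in \cite{IN24}.

\begin{theorem}\label{Thm:Sphere}
Let $2\le n\le6$ and assume \eqref{Eq:W}. For every $\eta>0$, the minimizers of $\mcE_\eta$ in $\mcA_\Sph$ are exactly $m_\eta^+$ and $m_\eta^-$.
\end{theorem}

\begin{theorem}\label{Thm:Ext}
Let $n\ge2$ and assume \eqref{Eq:W}. For all $\eps,\eta>0$, the minimizers of $\mcE_{\eps,\eta}$ in $\mcA$ are exactly $m_{\eps,\eta}^+$ and $m_{\eps,\eta}^-$. In particular, the minimizer is unique in the non-escaping case.
\end{theorem}

Here is what was known. For $n\ge7$ there is no escape: $(\frac x{|x|},0)$ is the only minimizer of $\mcE_\eta$ by J\"ager and Kaul \cite{JK}, and Theorem \ref{Thm:Ext} follows from Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ18,INSZ20}. For $\tilde W\equiv0$, the results are contained in \cite{JK,SS,INSZ20}. In that case all components of $m$ solve the same linear equation, and one positive component controls the others. This mechanism is lost when $\tilde W\not\equiv 0$. Local minimality was proved by Hang and Lin \cite{HL} for $\mcE_\eta$ with $n=2$ and $\tilde W(t)=t$, and in \cite{IN24} in general. The limit $\eta\to0$ is the $\RR^n$-valued Ginzburg-Landau problem of \cite[Problem 10]{BBH}. For the potential $W(t)=t^2/2$, it was recently solved by Chen, Liu, Wei and Yang \cite{CLWY} when $n=2$, and by Ignat and Nguyen \cite{IN26} when $3\le n\le6$.

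For recent minimality results in neighboring models, see \cite{DLLM} on constraint maps and \cite{DMSS,Duan} on planar skyrmions. The last two works use calibrations whose weights are functions of the competitor, as ours are.

We now describe the proof. One step resembles the argument of \cite{CLWY,IN26}. There, a competitor in the ball is turned into a competitor for an entire vortex that is known to be minimizing. The resulting inequality is subtracted from the one to be proved, and the remainder is nonnegative because a scalar function of $r$ has a sign. The transformation used there is multiplication by a quotient of radial profiles, which does not respect the constraint $|m|=1$. We also subtract an inequality, but for a different reference problem. Our reference is the singular entire vortex $x/|x|$, and the reference energy is chosen according to the competitor. This yields an inequality in which no potential appears.

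To state it, let $v^\sharp$ denote the Schwarz (radially nonincreasing) symmetrization of a function $v\ge0$ on $B$. For $u:B\to\RR^n$ with $|u|\le1$, define
\[
u^*(x)=f(|x|)\frac x{|x|},\qquad\text{where } f(|x|)=1-(1-|u|)^\sharp(x).
\]
Thus $f$ is nondecreasing, and $|u^*|$ and $|u|$ are equimeasurable.

\begin{theorem}\label{Thm:Sym}
Let $n\ge2$ and let $u\in H^1(B,\RR^n)$ satisfy $|u|\le1$ in $B$ and $u(x)=x$ on $\partial B$. Then $u^*\in H^1(B,\RR^n)$, $u^*(x)=x$ on $\partial B$, and
\begin{equation}\label{Eq:Sym}
\int_B|\nabla u^*|^2\,dx\le\int_B|\nabla u|^2\,dx.
\end{equation}
If moreover $u$ is Lipschitz, $f\in C^1((0,1))$ and $f'>0$ in $(0,1)$, then equality holds only if $u=u^*$.
\end{theorem}

This also frees the symmetry result of \cite{CLWY,IN26} from any convexity of the potential.

\begin{corollary}\label{Cor:GL}
Let $n\ge2$, $\eps>0$, and let $W\in C^2((-\infty,1])$ satisfy only $W\ge0$ and $W(0)=0$. Then every minimizer of $\int_B[|\nabla u|^2+\eps^{-2}W(1-|u|^2)]\,dx$ among $u\in H^1(B,\RR^n)$ with $u(x)=x$ on $\partial B$ has the form $f(|x|)\frac x{|x|}$.
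\end{corollary}

The reference inequality behind Theorem \ref{Thm:Sym} is as follows. Write $B_s$ for the ball of radius $s$ centered at the origin and $P$ for the perimeter in $\RR^n$. Let $\Omega\subset B$ have the volume of $B_s$, let $\omega$ be a unit vector field on $B\setminus\Omega$ with $\omega(x)=x$ on $\partial B$, and set $\xi=|\nabla\omega|/\sqrt{n-1}$. Note that $\xi=1/|x|$ for $\omega=x/|x|$. We show that, for every nondecreasing convex $\Psi$,
\begin{equation}\label{Eq:D}
\mcD_\Psi(\omega,\Omega):=(n-1)\Big[\int_{B\setminus\Omega}\Psi(\xi)\,dx-\int_{B\setminus B_s}\Psi\Big(\frac1{|x|}\Big)\,dx\Big]+\Psi'\Big(\frac1s\Big)\big[P(\Omega)-P(B_s)\big]
\end{equation}
is nonnegative. We apply this to $\omega=u/|u|$ and to the sublevel sets of $|u|$, and subtract a weighted integral of these quantities from $\int_B|\nabla u|^2-\int_B|\nabla u^*|^2$. For a suitable $\Psi$, the scalar inequality that remains is $(f^2/r)'\le(f')^2$, which holds for every $f$.

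The main difficulty is to prove $\mcD_\Psi\ge0$. In the plane, such a bound is in the spirit of the ball constructions of Jerrard \cite{Jerrard} and Sandier \cite{Sandier}. For $n\ge3$, the degree gives no lower bound for $\int|\nabla\omega|$ on a hypersurface, so a different tool is needed. We take it from scalar curvature geometry. A failure of the inequality would produce a set whose boundary has, in a weak sense, mean curvature larger than $(n-1)\xi$. This is a variant of Gromov's $\mu$-bubbles \cite{Gromov}. For smooth domains, obstructions to such mean curvature bounds are known; see \cite{Gromov,Lott}, and \cite{Brendle,WWZ} for versions with the trace norm of the differential. We prove the version we need for sets of finite perimeter, using a Dirac operator with a potential as in \cite{Callias,Witten,CZ}. No regularity theory for the set is required.

Section \ref{Sec2} contains the calibration and deduces all the results above from $\mcD_\Psi\ge0$. Section \ref{Sec3} gives the Dirac operator argument. In Section \ref{Sec4} we prove $\mcD_\Psi\ge0$ and record a consequence for $\Sph^{n-1}$-valued maps. A classical index computation is recalled in the appendix.

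\section{Reduction to the singular vortex}\label{Sec2}

In the first two lemmas, $u$ is a Lipschitz map as in Theorem \ref{Thm:Sym} and $\rho=|u|$. Schwarz symmetrization preserves Lipschitz continuity of functions vanishing on $\partial B$, so $f$ is Lipschitz and $f(1)=1$. Since $u$ has degree one on $\partial B$, it has a zero, so $f(0)=0$. We first choose the reference energy $\Psi$ and the weight $\gamma$.

\begin{lemma}\label{Lem:Psi}
There exist a nondecreasing absolutely continuous function $\gamma$ on $[0,1]$ with $\gamma(0)=0$, and a convex function $\Psi\in C^1([0,\infty))$ with $\Psi(0)=0$ and $\Psi'>0$, such that:
\begin{enumerate}[(a)]
\item $\gamma(r)\Psi'(1/r)=f(r)^2/r$ in $(0,1]$, and $\gamma'(r)\Psi'(1/r)\le f'(r)^2$ a.e. in $(0,1)$.
\item For $r\in(0,1]$, the function $t\mapsto f(r)^2t^2-2\gamma(r)\Psi(t)$ attains its minimum over $[0,\infty)$ at $t=1/r$. If $f'>0$ in $(0,1)$, there is no other minimum point.
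\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_0\in[0,1)$ be the largest zero of $f$. On $(r_0,1]$, set
\[
b=\frac{f^2}r,\qquad \gamma(r)=\exp\Big(-\int_r^1\Big(\frac{b'}b\Big)_+\Big),\qquad \psi=\frac b\gamma .
\]
As $b(1)=1$, we have $\gamma\le b$. Since $f$ is Lipschitz, it follows that $\gamma(r)\to0$ as $r\searrow r_0$. We put $\gamma=0$ on $[0,r_0]$, and $\gamma$ is then absolutely continuous. From $b'/b=2f'/f-1/r$ we get
\[
\frac{\psi'}\psi=\min\Big\{0,\frac{b'}b\Big\}\le0,\qquad \frac{(r\psi)'}{r\psi}=\min\Big\{\frac1r,\frac{2f'}f\Big\}\ge0 .
\]
In particular $1\le\psi\le1/r$. Extend $\psi$ continuously by a constant on $[1,\infty)$ and, if $r_0>0$, on $(0,r_0]$. Then $\psi$ is nonincreasing and $r\psi$ is nondecreasing on $(0,\infty)$. If $f'>0$ in $(0,1)$, then $r\psi$ is strictly increasing. Define the convex function
\[
\Psi(t)=\int_0^t\psi(1/\sigma)\,d\sigma .
\]

Both assertions are trivial for $r\le r_0$. For $r>r_0$ we have $\gamma\psi=b$ and $\gamma'\psi=(b')_+$, and
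\[
(f')^2-b'=\Big(f'-\frac fr\Big)^2\ge0 .
\]
This proves (a). The derivative of the function in (b) is
\[
2\gamma(r)\,t\,\Big[r\psi(r)-\frac1t\psi\Big(\frac1t\Big)\Big],
\]
so (b) follows from the monotonicity of $r\psi$.
\end{proof}

Let $J$ be the set of $s\in(0,1)$ at which $f'(s)$ exists and is positive. For $s\in J$ we have $0<f(s)<1$, and we set
\[
\Omega_s=\{\rho<f(s)\}\Subset B,\qquad \omega_s=\frac u{\max\{\rho,f(s)\}},\qquad d(s)=P(\Omega_s)-P(B_s).
\]
Then $|\Omega_s|=|B_s|$, so $d(s)\ge0$ by the isoperimetric inequality.

We need three functions of the level $\tau\in[0,1]$. Let $p(\tau)=f'(s)$ if $\tau=f(s)$ with $s\in J$, and $p(\tau)=0$ otherwise, so that $f'=p\circ f$ a.e. By Lemma \ref{Lem:Psi}(a), $\gamma'=0$ a.e. outside $J$. Hence $\gamma$ is constant wherever $f$ is, and $\gamma=\Gamma\circ f$ for a nondecreasing $\Gamma$. Finally, let
\[
H(\tau)=\min_{t\ge0}\big[\tau^2t^2-2\Gamma(\tau)\Psi(t)\big].
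\]
Put $\xi=|\nabla(u/\rho)|/\sqrt{n-1}$ on $\{\rho>0\}$ and $\xi=0$ elsewhere. Then, a.e. in $B$,
\begin{equation}\label{Eq:R}
|\nabla u|^2=|\nabla\rho|^2+(n-1)\rho^2\xi^2,\qquad R:=\rho^2\xi^2-2\Gamma(\rho)\Psi(\xi)-H(\rho)\ge0 .
\end{equation}

\begin{lemma}\label{Lem:Cal}
We have
\begin{multline}\label{Eq:Cal}
\int_B|\nabla u|^2\,dx-\int_B|\nabla u^*|^2\,dx-2\int_J\gamma'(s)\,\mcD_\Psi(\omega_s,\Omega_s)\,ds\\
=\int_B\big(|\nabla\rho|-p(\rho)\big)^2\,dx+(n-1)\int_BR\,dx+2\int_J\Big[f'(s)^2-\gamma'(s)\Psi'\Big(\frac1s\Big)\Big]d(s)\,ds .
\end{multline}
All the integrals are finite, and the three terms on the right are nonnegative.
\end{lemma}

\begin{proof}
The coarea formula with the substitution $\tau=f(s)$, and equimeasurability, give
\[
\int_Bp(\rho)|\nabla\rho|\,dx=\int_Jf'(s)^2P(\Omega_s)\,ds,\qquad
\int_Bp(\rho)^2\,dx=\int_Bf'(|x|)^2\,dx=\int_Jf'(s)^2P(B_s)\,ds .
\]
In particular $P(\Omega_s)<\infty$ for a.e. $s\in J$. Expanding the square, we find
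\begin{equation}\label{Eq:Mod}
\int_B|\nabla\rho|^2\,dx-\int_Bf'(|x|)^2\,dx=\int_B\big(|\nabla\rho|-p(\rho)\big)^2\,dx+2\int_Jf'(s)^2d(s)\,ds .
\end{equation}

By Lemma \ref{Lem:Psi}(b),
\[
H(f(r))=\frac{f(r)^2}{r^2}-2\gamma(r)\Psi\Big(\frac1r\Big).
\]
This is bounded, because $0\le\gamma\Psi(1/r)\le\gamma\Psi'(1/r)/r=f^2/r^2$. By \eqref{Eq:R}, $\Gamma(\rho)\Psi(\xi)$ and $R$ are then bounded too. Since $\int_BH(\rho)\,dx=\int_BH(f(|x|))\,dx$, we obtain
\[
\int_B\rho^2\xi^2\,dx-\int_B\frac{f^2}{r^2}\,dx=\int_BR\,dx+2\int_B\Gamma(\rho)\Psi(\xi)\,dx-2\int_B\gamma(r)\Psi\Big(\frac1r\Big)\,dx .
\]
Now $\Gamma(\rho)=\int_J\gamma'(s)\mathbf 1_{B\setminus\Omega_s}\,ds$ and $\gamma(|x|)=\int_J\gamma'(s)\mathbf 1_{B\setminus B_s}(x)\,ds$. Also $\nabla\omega_s=\nabla(u/\rho)$ a.e. in $B\setminus\Omega_s$. By Fubini's theorem and \eqref{Eq:D},
\begin{multline}\label{Eq:Dir}
(n-1)\Big[\int_B\rho^2\xi^2\,dx-\int_B\frac{f^2}{r^2}\,dx\Big]\\
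=(n-1)\int_BR\,dx+2\int_J\gamma'(s)\Big[\mcD_\Psi(\omega_s,\Omega_s)-\Psi'\Big(\frac1s\Big)d(s)\Big]\,ds .
\end{multline}
As $|\nabla u^*|^2=(f')^2+(n-1)f^2/r^2$, the sum of \eqref{Eq:Mod} and \eqref{Eq:Dir} is \eqref{Eq:Cal}. The signs follow from \eqref{Eq:R}, Lemma \ref{Lem:Psi}(a) and $d\ge0$.
\end{proof}

It remains to know the sign of the subtracted term. The following statement is proved in Section \ref{Sec4}, independently of the rest of this section.

\begin{proposition}\label{Prop:Key}
Let $n\ge2$ and let $\Omega\subset B$ be a set of finite perimeter with $|\Omega|=|B_s|$, $s>0$. Let $\omega:\bar B\to\RR^n$ be Lipschitz, with $|\omega|\le1$ in $B$, $|\omega|=1$ in $B\setminus\Omega$ and $\omega(x)=x$ on $\partial B$. Then $\mcD_\Psi(\omega,\Omega)\ge0$ for every nondecreasing convex $\Psi\in C^1([0,\infty))$.
\end{proposition}

Granting this, we prove the results stated in the introduction.

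\begin{proof}[Proof of Theorem \ref{Thm:Sym}]
For Lipschitz $u$, \eqref{Eq:Sym} follows from Lemma \ref{Lem:Cal} and Proposition \ref{Prop:Key}. In general, approximate $u$ in $H^1$ by maps in $x+C_c^\infty(B,\RR^n)$, and compose these with the nearest point projection onto $\bar B$. This gives admissible Lipschitz maps $u_j\to u$ in $L^2$ with $\limsup\|\nabla u_j\|_{L^2}\le\|\nabla u\|_{L^2}$. Symmetrization is a contraction in $L^2$, so $u_j^*\to u^*$ in $L^2$. By \eqref{Eq:Sym} for $u_j$, the convergence is also weak in $H^1$. The first assertion follows.

Suppose now that equality holds, under the additional hypotheses. By \eqref{Eq:Cal}, $|\nabla\rho|=p(\rho)$ and $R=0$ a.e. The function $\sigma=f^{-1}\circ\rho:\bar B\to[0,1]$ is continuous. On the open set $\{0<\sigma<1\}$ it is locally Lipschitz with $|\nabla\sigma|=1$ a.e., so it is $1$-Lipschitz on $\bar B$. Since $\sigma=1$ on $\partial B$, we get $\sigma(x)\ge|x|$. But $\sigma$ and $|x|$ are equimeasurable, so $\sigma(x)=|x|$, that is, $\rho(x)=f(|x|)$.

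Then $R=0$ and Lemma \ref{Lem:Psi}(b) give $\xi=1/|x|$. The unit field $\omega=u/\rho$ is locally Lipschitz in $\bar B\setminus\{0\}$ and satisfies
\[
\dv\omega=\nabla\omega:(I-\omega\otimes\omega)\le\sqrt{n-1}\,|\nabla\omega|=\frac{n-1}{|x|}.
\]
Both sides have integral $P(B)$ over $B$. So equality holds a.e., which means that $\nabla\omega=(I-\omega\otimes\omega)/|x|$. Hence $a=\omega\cdot x/|x|$ solves $r\partial_ra=1-a^2$ along each ray, with $a=1$ at $r=1$. Thus $a\equiv1$ and $u=u^*$.
\end{proof}

For $m=(u,z)\in\mcA$ with $|m|\le1$, define the symmetric map $m^*=(u^*,|z|^\sharp)\in\mcA$. By the classical P\'olya-Szeg\H o inequality and equimeasurability,
\begin{equation}\label{Eq:PS}
\int_B\big|\nabla|z|^\sharp\big|^2\,dx\le\int_B|\nabla z|^2\,dx,\qquad \int_B\tilde W\big((|z|^\sharp)^2\big)\,dx=\int_B\tilde W(z^2)\,dx .
\end{equation}
We use the following case of equality. Suppose that $|z|^\sharp=g(|x|)$, where $g\in C^1((0,1))$, $g>0$ and $g'<0$ in $(0,1)$. Then
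\begin{equation}\label{Eq:BZ}
\text{equality in \eqref{Eq:PS} implies } z=g(|x|)\text{ or }z=-g(|x|).
\end{equation}
Indeed, $\nabla|z|^\sharp\ne0$ a.e. in $B$, so by the theorem of Brothers and Ziemer \cite{BZ}, $|z|$ (extended by zero) is a translate of $|z|^\sharp$. The translation is trivial, since $|z|$ vanishes outside $B$. Then $z/g\in H^1_{loc}(B\setminus\{0\})$ takes only the values $\pm1$, so it is constant.

\begin{proof}[Proof of Theorem \ref{Thm:Sphere}]
A minimizer exists by the direct method. Let $m=(u,z)$ be any minimizer. Since $|u|=(1-z^2)^{1/2}$ is a decreasing function of $|z|$, we have $|m^*|=1$. By \eqref{Eq:Sym} and \eqref{Eq:PS}, $m^*$ is also a minimizer, and both inequalities are equalities. By (R1), $m^*=m_\eta^+$. By \eqref{Eq:BZ}, we may assume that $z=g_\eta(|x|)$.

The Euler-Lagrange system for $m$ is
\[
-\Delta u=\ell u,\qquad-\Delta z+\frac1{\eta^2}\tilde W'(z^2)z=\ell z,\qquad \ell=|\nabla m|^2+\frac1{\eta^2}\tilde W'(z^2)z^2\in L^1(B).
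\]
As $z=g_\eta>0$, the second equation determines $\ell$. So $\ell$ equals the corresponding multiplier of $m_\eta^+$, which is bounded by (R1). Hence $\Delta u\in L^\infty$ and $u\in C^1(\bar B)$. The equality case of Theorem \ref{Thm:Sym} gives $u=u^*$, and so $m=m_\eta^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Ext}]
Again a minimizer exists, and we let $m=(u,z)$ be any minimizer. Projecting $m$ onto the closed unit ball does not increase the potential terms, since $W\ge0=W(0)$ and $\tilde W$ is nondecreasing. It lowers $\int_B|\nabla m|^2$ by at least $\int_B|\nabla(|m|-1)_+|^2$. Hence $|m|\le1$, and the Euler-Lagrange system gives $m\in C^1(\bar B)$.

Next we check that
\begin{equation}\label{Eq:Lor}
\int_BW(1-|m^*|^2)\,dx\le\int_BW(1-|m|^2)\,dx,
\end{equation}
which is a case of Lorentz's inequality \cite{Lorentz}. We have
\[
W(1-|m|^2)=W(1-|u|^2)+W(1-z^2)-W(1)+\int_0^{|u|^2}\!\!\int_0^{z^2}W''(1-s-t)\,dt\,ds .
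\]
The integrals over $B$ of the first three terms are the same for $m$ and $m^*$. For the last term, note that $W''\ge0$ and
\[
\big|\{|u|^2>s\}\cap\{z^2>t\}\big|\ge\Big(\big|\{|u|^2>s\}\big|+\big|\{z^2>t\}\big|-|B|\Big)_+ .
\]
The right side is the same for $m$ and $m^*$. For $m^*$ equality holds, because the two sets are an outer annulus and a centered ball. This proves \eqref{Eq:Lor}.

By \eqref{Eq:Sym}, \eqref{Eq:PS} and \eqref{Eq:Lor}, $m^*$ is a minimizer and all three are equalities. By (R2), $m^*=m^+_{\eps,\eta}$, and the equality case of Theorem \ref{Thm:Sym} gives $u=u^*$. If $g_{\eps,\eta}\equiv0$, then $z=0$ by equimeasurability. Otherwise $z=\pm g_{\eps,\eta}$ by \eqref{Eq:BZ}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:GL}]
As above, a minimizer $u$ satisfies $|u|\le1$ and $u\in C^1(\bar B)$. By \eqref{Eq:Sym}, $u^*$ is a minimizer too, and equality holds in \eqref{Eq:Sym}. So the nondecreasing profile $f$ is a $C^3$ solution of
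\[
f''+\frac{n-1}rf'-\frac{n-1}{r^2}f=-\frac1{\eps^2}W'(1-f^2)f\quad\text{in }(0,1).
\]
Suppose that $f'(r)=0$ for some $r\in(0,1)$. Then $f''(r)=0$ and $f'''(r)\ge0$, while the differentiated equation gives $f'''(r)=-2(n-1)f(r)/r^3$. Thus $f(r)=f'(r)=0$, which forces $f\equiv0$, a contradiction. Hence $f'>0$, and Theorem \ref{Thm:Sym} gives $u=u^*$.
\end{proof}

\section{An obstruction from the Dirac operator}\label{Sec3}

In this section and the next, $\omega$ and $\Omega$ are as in Proposition \ref{Prop:Key}, and $\omega$ is extended by $x/|x|$ outside $B$. The function $\xi=|\nabla\omega|/\sqrt{n-1}$ is then bounded on $\RR^n$. We write $E^c=\RR^n\setminus E$, and $\partial^*E$ for the reduced boundary. Our aim is to show that no set containing $\Omega$ has mean curvature uniformly larger than $(n-1)\xi$, in the following sense.

\begin{proposition}\label{Prop:NoBarrier}
Let $E\supset\Omega$ have finite volume and finite perimeter. There are no $\delta,\kappa>0$ such that
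\begin{equation}\label{Eq:Barrier}
P(E\cup F)\ge P(E)+\int_{F\setminus E}\big[(n-1)\xi+\delta\big]\,dx
\end{equation}
for all bounded smooth open sets $F$ with $|F|\le\kappa$.
\end{proposition}

Let $\Lambda$ be the exterior algebra of $\RR^n$ with its standard inner product. Let $a_i$ be exterior multiplication by the $i$-th basis vector and $a_i^*$ its adjoint, so that $a_ia_j^*+a_j^*a_i=\delta_{ij}$. For $v\in\RR^n$, put
\[
c_i=a_i-a_i^*,\qquad \hat c_i=a_i+a_i^*,\qquad c(v)=\sum_iv_ic_i,\qquad\hat c(v)=\sum_iv_i\hat c_i .
\]
Then $c(v)$ is skew-symmetric, $\hat c(v)$ is symmetric, and
\[
c(v)^2=-|v|^2,\qquad\hat c(v)^2=|v|^2,\qquad c(v)\hat c(w)=-\hat c(w)c(v).
\]
In particular $|c(v)\phi|=|\hat c(v)\phi|=|v||\phi|$. For a bounded measurable vector field $X$, define operators from $H^1(\RR^n,\Lambda)$ to $L^2(\RR^n,\Lambda)$ by
\[
D=\sum_ic_i\partial_i,\qquad D_X=D+\hat c(X).
\]
As $D$ is symmetric and $D^2=-\Delta$, we have $\|D\phi\|_{L^2}=\|\nabla\phi\|_{L^2}$. The algebraic rules also give $\langle c_i\phi,\hat c(X)\partial_i\phi\rangle=\langle c_i\partial_i\phi,\hat c(X)\phi\rangle$. Hence, for Lipschitz $X$ and smooth $\phi$,
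\begin{equation}\label{Eq:Cross}
2\langle D\phi,\hat c(X)\phi\rangle=\sum_i\partial_i\langle c_i\phi,\hat c(X)\phi\rangle-\sum_i\langle c_i\phi,\hat c(\partial_iX)\phi\rangle\quad\text{a.e.}
\end{equation}

\begin{lemma}\label{Lem:Weitz}
Let $E$ be as in Proposition \ref{Prop:NoBarrier}, let $\lambda>0$ and let $X=\lambda\mathbf 1_{E^c}\,\omega$. Then, for $\phi\in C_c^\infty(\RR^n,\Lambda)$,
\[
\int_{\RR^n}|D_X\phi|^2\,dx\ge\int_{\RR^n}|\nabla\phi|^2\,dx+\int_{E^c}\big[\lambda^2-\lambda(n-1)\xi\big]|\phi|^2\,dx-\lambda\int_{\partial^*E}|\phi|^2\,d\mcH^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $Y_i=\langle c_i\phi,\hat c(\omega)\phi\rangle$. Since $|\omega|=1$ in $E^c$, identity \eqref{Eq:Cross} for the field $\omega$ gives
\[
\int_{\RR^n}|D_X\phi|^2\,dx=\int_{\RR^n}|\nabla\phi|^2\,dx+\int_{E^c}\Big[\lambda^2|\phi|^2+\lambda\dv Y-\lambda\sum_i\langle c_i\phi,\hat c(\partial_i\omega)\phi\rangle\Big]\,dx .
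\]
The field $Y$ is Lipschitz with compact support. For a unit vector $\nu$ we have $|Y\cdot\nu|=|\langle c(\nu)\phi,\hat c(\omega)\phi\rangle|\le|\phi|^2$. By the Gauss-Green theorem,
\[
\int_{E^c}\dv Y\,dx\ge-\int_{\partial^*E}|\phi|^2\,d\mcH^{n-1}.
\]
At a.e. point of $E^c$ we have $\omega\cdot\partial_i\omega=0$ for all $i$, so $\nabla\omega$ has rank at most $n-1$. Choose an orthonormal basis $v_1,\dots,v_n$ with $\partial_{v_n}\omega=0$ at that point. The sum over $i$ does not depend on the basis, so
\[
\sum_i\langle c_i\phi,\hat c(\partial_i\omega)\phi\rangle=\sum_{i<n}\langle c(v_i)\phi,\hat c(\partial_{v_i}\omega)\phi\rangle\le\sum_{i<n}|\partial_{v_i}\omega|\,|\phi|^2\le(n-1)\xi|\phi|^2 .
\]
The lemma follows.
\end{proof}

Condition \eqref{Eq:Barrier} controls exactly the two negative terms in Lemma \ref{Lem:Weitz}.

\begin{lemma}\label{Lem:Trace}
Suppose that \eqref{Eq:Barrier} holds for some $\delta,\kappa>0$. There is $C_0=C_0(n,\kappa)$ such that, for all $\lambda>0$ and $\phi\in C_c^\infty(\RR^n,\Lambda)$,
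\[
\lambda\int_{\partial^*E}|\phi|^2\,d\mcH^{n-1}+\lambda\int_{E^c}\big[(n-1)\xi+\delta\big]|\phi|^2\,dx\le\int_{E^c}\big[|\nabla\phi|^2+(\lambda^2+C_0)|\phi|^2\big]\,dx .
\]
\end{lemma}

\begin{proof}
Let $E^{(0)}$ be the set of points where $E$ has density zero. It agrees with $E^c$ up to a Lebesgue null set. For a bounded smooth open set $F$, the formula for the perimeter of a union \cite[Theorem 16.3]{Maggi} gives
\[
P(E\cup F)\le\mcH^{n-1}(\partial^*E\setminus F)+\mcH^{n-1}(\partial F\cap E^{(0)}).
\]
If $|F|\le\kappa$, then \eqref{Eq:Barrier} implies
\[
\mcH^{n-1}(\partial^*E\cap F)+\int_{F\setminus E}\big[(n-1)\xi+\delta\big]\,dx\le\mcH^{n-1}(\partial F\cap E^{(0)}).
\]
Let $\chi\in C_c^\infty(\RR^n)$ be nonnegative, with support of volume at most $\kappa$. By Sard's theorem, we may take $F=\{\chi>t\}$ for a.e. $t>0$. Integrating in $t$ and using the coarea formula, we get
\begin{equation}\label{Eq:chi}
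\int_{\partial^*E}\chi\,d\mcH^{n-1}+\int_{E^c}\big[(n-1)\xi+\delta\big]\chi\,dx\le\int_{E^c}|\nabla\chi|\,dx .
\end{equation}

Take a locally finite family $\zeta_j\in C_c^\infty(\RR^n)$, made of lattice translates of one function, with supports of volume at most $\kappa$ and $\sum_j\zeta_j^2=1$. Let $C_0=\sup\sum_j|\nabla\zeta_j|^2$. For $\chi_j=|\zeta_j\phi|^2$ we have
\[
\lambda\sum_j|\nabla\chi_j|\le\sum_j\big[|\nabla(\zeta_j\phi)|^2+\lambda^2|\zeta_j\phi|^2\big]\le|\nabla\phi|^2+(C_0+\lambda^2)|\phi|^2,
\]
where we used $\sum_j\zeta_j\nabla\zeta_j=0$. Apply \eqref{Eq:chi} to each $\chi_j$ and sum over $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:NoBarrier}]
Suppose that \eqref{Eq:Barrier} holds. Fix $\lambda>C_0/\delta$ and let $X=\lambda\mathbf 1_{E^c}\,\omega$. Lemmas \ref{Lem:Weitz} and \ref{Lem:Trace} give
\[
\int_{\RR^n}|D_X\phi|^2\,dx\ge\int_E|\nabla\phi|^2\,dx+(\lambda\delta-C_0)\int_{E^c}|\phi|^2\,dx
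\]
for $\phi\in C_c^\infty(\RR^n,\Lambda)$, and hence for all $\phi\in H^1(\RR^n,\Lambda)$. If $D_X\phi=0$, then $\nabla\phi=0$ a.e. in $E$ and $\phi=0$ a.e. in $E^c$. The latter implies $\nabla\phi=0$ a.e. in $E^c$. So $\phi$ is constant, and therefore zero. Thus $D_X$ is injective.

On the other hand, $X=\lambda x/|x|$ outside $E\cup B$, which has finite volume. By Lemma \ref{Lem:Index} in the appendix, $D_X$ has a nontrivial kernel. This is a contradiction.
\end{proof}

\section{Minimality of the singular vortex for convex energies}\label{Sec4}

Proposition \ref{Prop:NoBarrier} allows us to enlarge $\Omega$ to any prescribed volume while controlling the growth of its perimeter.

\begin{lemma}\label{Lem:Grow}
For all $t>s$ and $\delta>0$, there is a set $E\supset\Omega$ with $|E|=|B_t|$ and
\[
P(E)\le P(\Omega)+(n-1)\int_{E\setminus\Omega}\xi\,dx+2\delta|B_t| .
\]
\end{lemma}

\begin{proof}
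Let $\mcX$ be the space of measurable sets $E$ with $\Omega\subset E\subset\RR^n$ and $|E|\le|B_t|$, modulo null sets. It is complete for the distance $|E\triangle E'|$. The functional
\[
\mcG(E)=P(E)-\int_{E\setminus\Omega}\big[(n-1)\xi+2\delta\big]\,dx
\]
is finite at $\Omega$. Since $\xi$ is bounded, $\mcG$ is lower semicontinuous and bounded below on $\mcX$. Ekeland's variational principle \cite{Ekeland} provides $E\in\mcX$ such that
\[
\mcG(E)\le\mcG(\Omega)\qquad\text{and}\qquad\mcG(E')\ge\mcG(E)-\delta|E\triangle E'|\quad\text{for all }E'\in\mcX .
\]
If $\kappa=|B_t|-|E|$ were positive, the choice $E'=E\cup F$ would give \eqref{Eq:Barrier}, contrary to Proposition \ref{Prop:NoBarrier}. Hence $|E|=|B_t|$, and $\mcG(E)\le\mcG(\Omega)$ yields the estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Key}]
Write $d=P(\Omega)-P(B_s)$. We claim that, for every $\mu\ge0$,
\begin{equation}\label{Eq:mu}
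(n-1)\int_{B\setminus\Omega}(\xi-\mu)_+\,dx\ge(n-1)\int_{B\setminus B_s}\Big(\frac1{|x|}-\mu\Big)_+dx-d\,\mathbf 1_{\{\mu<1/s\}} .
\end{equation}
For $\mu\ge1/s$ the right side is zero. Let $0<\mu<1/s$, and take $E$ from Lemma \ref{Lem:Grow} with $t=1/\mu$. We have $|E\setminus\Omega|=|B_t\setminus B_s|$, and the isoperimetric inequality gives
\[
P(E)-P(\Omega)\ge P(B_t)-P(B_s)-d=\int_{B_t\setminus B_s}\frac{n-1}{|x|}\,dx-d .
\]
Therefore
\begin{align*}
(n-1)\int_{\RR^n\setminus\Omega}(\xi-\mu)_+\,dx&\ge(n-1)\int_{E\setminus\Omega}(\xi-\mu)\,dx\\
&\ge(n-1)\int_{\RR^n\setminus B_s}\Big(\frac1{|x|}-\mu\Big)_+dx-d-2\delta|B_t| .
\end{align*}
Let $\delta\to0$. Outside $B$ we have $\xi=1/|x|$, so the contributions of $\RR^n\setminus B$ to the first and last integrals are equal and finite. This proves \eqref{Eq:mu} for $\mu>0$. The case $\mu=0$ follows by monotone convergence.

Finally, write
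\[
\Psi(t)=\Psi(0)+\int_{[0,\infty)}(t-\mu)_+\,d\pi(\mu),
\]
where $\pi$ is the nonnegative measure with $\pi([0,t))=\Psi'(t)$ for $t>0$. The constant $\Psi(0)$ does not contribute to \eqref{Eq:D}, because $|\Omega|=|B_s|$. Integrating \eqref{Eq:mu} against $\pi$ gives $\mcD_\Psi(\omega,\Omega)\ge0$.
\end{proof}

We close with the case where no set is removed. For powers $\Psi(t)=t^p$, $1\le p<n$, the next statement is known; see \cite{BCL,Lin,CG}, the recent paper \cite{Li}, and the references there.

\begin{corollary}\label{Cor:Hedgehog}
Let $n\ge2$ and let $\Psi:[0,\infty)\to[0,\infty)$ be nondecreasing and convex. Then $x/|x|$ minimizes $\int_B\Psi(|\nabla v|)\,dx$ among all $v\in W^{1,1}(B,\Sph^{n-1})$ with $v(x)=x$ on $\partial B$.
\end{corollary}

\begin{proof}
By superposition, it suffices to treat $\Psi(t)=(t/\sqrt{n-1}-\mu)_+$ with $\mu\ge0$. Take $u_j\in x+C_c^\infty(B,\RR^n)$ converging to $v$ in $W^{1,1}$ and a.e. Since $v\cdot\partial_iv=0$, dominated convergence gives $\int_B\big|\nabla|u_j|\big|\,dx\to0$. Fix $\theta\in(0,1)$. By the coarea formula, there are $\tau_j\in(\theta,1)$ such that the nonempty open sets $\{|u_j|<\tau_j\}$ have perimeter, and hence volume, tending to zero. Apply \eqref{Eq:mu} to these sets and to $\omega_j=u_j/\max\{|u_j|,\tau_j\}$, which satisfies $|\nabla\omega_j|\le|\nabla u_j|/\theta$. Then let $j\to\infty$ and $\theta\to1$.
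\end{proof}

\appendix
\section{An index computation}

The following is a special case of the index theorem of Callias \cite{Callias}. Since our field $X$ is discontinuous, we include the proof, which uses Witten's deformation \cite{Witten}.

\begin{lemma}\label{Lem:Index}
Let $\lambda>0$ and let $X\in L^\infty(\RR^n,\RR^n)$ be equal to $\lambda x/|x|$ outside a set of finite volume. Then $D_X\phi=0$ for some nonzero $\phi\in H^1(\RR^n,\Lambda)$.
\end{lemma}

\begin{proof}
Let $h=\lambda(1+|x|^2)^{1/2}$. Its Hessian $(h_{ij})$ is positive definite, and $|\nabla h|^2-\Delta h\to\lambda^2$ at infinity. The anticommutation relations give
\[
\sum_{i,j}h_{ij}\langle c_i\phi,\hat c_j\phi\rangle=\Delta h\,|\phi|^2-2Q(\phi),\qquad Q(\phi)=\sum_{i,j}h_{ij}\langle a_i^*\phi,a_j^*\phi\rangle\ge0 .
\]
By \eqref{Eq:Cross} and density, for all $\phi\in H^1(\RR^n,\Lambda)$,
\begin{align*}
\int_{\RR^n}|D_{\nabla h}\phi|^2\,dx&=\int_{\RR^n}\Big[|\nabla\phi|^2+(|\nabla h|^2-\Delta h)|\phi|^2+2Q(\phi)\Big]\,dx\\
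&=\int_{\RR^n}\Big[\sum_i|\partial_i\phi+(\partial_ih)\phi|^2+2Q(\phi)\Big]\,dx .
\end{align*}
The first line gives $\|\phi\|_{H^1}\le C(\|D_{\nabla h}\phi\|_{L^2}+\|\phi\|_{L^2(B_L)})$ for some $C$ and $L$, so $D_{\nabla h}$ has closed range. By the second line, $\phi$ is in the kernel exactly when $a_i^*\phi=0$ for all $i$ and $e^h\phi$ is constant. So the kernel is spanned by the $0$-form $e^{-h}$.

The operator $D_{\nabla h}$ is self-adjoint on $L^2$ with domain $H^1$, being a bounded symmetric perturbation of $D$. It exchanges forms of even and odd degree. Therefore
\[
D_{\nabla h}:H^1(\RR^n,\Lambda^{\rm even})\to L^2(\RR^n,\Lambda^{\rm odd})
\]
is onto and has a one-dimensional kernel. It is thus Fredholm of index $1$.

The field $X-\nabla h$ is a uniform limit of bounded fields that vanish outside sets of finite volume. Multiplication by such a field is compact from $H^1$ to $L^2$: use Rellich's theorem on a large ball, and the H\"older and Sobolev inequalities outside it. Hence $D_X-D_{\nabla h}$ is compact. So $D_X$ also has index $1$ between these spaces, and its kernel is nontrivial.
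\end{proof}

\end{document}
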